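\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assume}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\nat}{\nabla^{\tau}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Optimal Gevrey stability of concave boundary layers\\ in three dimensions}
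\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Prandtl expansions with a strictly concave profile are nonlinearly stable in the Gevrey class $\frac32$, for the three-dimensional Navier--Stokes equations in a bounded domain of arbitrary shape. Without strictness we obtain the class $\frac43$. No symmetry is imposed on the perturbation. With slightly more regularity, stability lasts as long as the expansion stays regular and concave. The exponent $\frac32$, which is dictated by the Tollmien--Schlichting instability, had been reached in \cite{GMM1,GMM2} for planar flows over a flat wall.
\end{abstract}

\section{Introduction}

This paper concerns the small viscosity limit of the three-dimensional Navier--Stokes equations
\begin{equation}\label{ns}
\pa_tu^\nu+u^\nu\cdot\na u^\nu-\nu\Delta u^\nu+\na p^\nu=0,\qquad \dv u^\nu=0,\qquad u^\nu|_{\pa D}=0 .
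\end{equation}
Here $D$ is a bounded domain of $\R^d\times\T^{3-d}$, $1\le d\le3$, so periodic channels and pipes are included. An external force could be added with no change below. Set $\eps=\sqrt\nu$. Let $y$ be the distance to the wall and $x'$ the nearest point of the wall. Prandtl's theory supplies approximate solutions which, near $\pa D$, read
\begin{equation}\label{expansion}
v=\sum_{i=0}^{i_*}\eps^i\Big(u^{E,i}(t,x)+u^{bl,i}(t,x',y/\eps)\Big).
\end{equation}
The field $u^{E,0}$ solves the Euler equations, and the correctors $u^{bl,i}$ decay as $Y=y/\eps\to\infty$. The profile $U=u^{E,0}|_{\pa D}+u^{bl,0}$ is tangent to the wall and solves the Prandtl system
\[
\pa_tU+\na_UU+V\pa_YU-\pa_Y^2U=-\na_{x'}p^E,\qquad \dv_{x'}U+\pa_YV=0,\qquad (U,V)|_{Y=0}=0 .
\]
Three kinds of mechanisms can destroy such a flow (see \cite{SH}):
\begin{itemize}
\item Inviscid instabilities, which require an inflexion point in some component of $U$.
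\item Tollmien--Schlichting waves, which are of viscous origin and affect concave profiles as well.
\item Mechanisms specific to three dimensions. Normal velocity creates much larger tangential velocity (lift-up), vortex lines are stretched, and a curved wall may carry G\"ortler vortices.
\end{itemize}
To justify \eqref{expansion} is to control $w=u^\nu-v$, which solves
\begin{equation}\label{pns}
\begin{gathered}
\pa_tw+v\cdot\na w+w\cdot\na v-\nu\Delta w+\na p=-w\cdot\na w+r,\\
\dv w=0,\qquad w|_{\pa D}=0,\qquad w|_{t=0}=w_0 .
\end{gathered}
\end{equation}
The remainder $r$ of the expansion and the initial perturbation $w_0$ are bounded by a high power of $\nu$.

For analytic data in a half-space, the justification is due to Sammartino and Caflisch \cite{SC}. Analyticity is in fact needed only near the wall \cite{Mae,FTZ,KVW}, and curved planar domains are treated in \cite{BNNT}. When inflexion points are present, the instabilities of \cite{Gr1,GN} leave no room for a less regular class.

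For concave profiles, the unstable modes built by Grenier, Guo and Nguyen \cite{GGN} grow like $e^{c\Lambda^{2/3}t}$ at frequencies $\Lambda\approx\nu^{-3/8}$. The best one can expect is thus stability in the Gevrey class $\frac32$. G\'erard-Varet, Maekawa and Masmoudi established it in the half-plane, first for shear layers \cite{GMM1} (see also \cite{CWZ}), then for general concave layers \cite{GMM2}. The latter paper is our starting point. Its proof rests on the stream function, on the scalar vorticity equation, and on Fourier formulas along a flat wall.

Much less is known in the physical dimension. The Prandtl system is well posed in the Gevrey class $2$ \cite{LMY}. In Sobolev spaces there is a theory when the direction of $U$ is independent of $Y$ \cite{LWY2}, and linear ill-posedness around shear flows that violate this condition \cite{LWY1}. Steady axisymmetric expansions are studied in \cite{GLMZ}. For \eqref{pns}, we know of no stability result beyond the analytic scale that allows general three-dimensional perturbations, or general perturbations along a curved wall.

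\emph{We show here that neither the third dimension nor the curvature of the wall costs any regularity: strictly concave layers are stable in the Gevrey class $\frac32$.} We add three comments before the statements.
\begin{itemize}
\item The heart of the matter is an estimate for the linearized system
\begin{equation}\label{ps}
\pa_tw+v\cdot\na w+w\cdot\na v-\nu\Delta w+\na p=f,\qquad \dv w=0,\qquad w|_{\pa D}=0,\qquad w|_{t=0}=w_0 .
\end{equation}
\item We borrow from \cite{GMM2} the time weights that depend on the number of derivatives, and the regularization of the weight $1/|\pa_Y^2U|$, whose use for boundary layers goes back to \cite{Gr2}. The special role of the normal velocity in parallel flows is classical \cite{Sq,SH}. For conormal derivatives in the inviscid limit, see \cite{MR}. What is new is the control of the three-dimensional coupling for non-parallel flows, and a treatment of the no-slip condition that needs neither an iteration nor a tangential Fourier transform.
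\item Like that of \cite{GMM2}, our theorem concerns the stability of a given expansion, and ``optimal'' refers to the growth rates of \cite{GGN}. We do not construct expansions in general. We do not know whether the exponent $\frac43$, obtained for degenerate profiles, is sharp. The inviscid limit for general Sobolev data is not addressed.
\end{itemize}

\section{Statements of the results}

We begin with the function spaces. Fix $s\in(1,\frac32]$ and assume that $\pa D$ is of Gevrey class $G^s$. We extend $y$ from a collar $\{y<y_0\}$ to a $G^s$ function on $\overline D$, with $y\ge y_0$ outside the collar, and set
\[
N=\na y,\qquad \pa_N=N\cdot\na,\qquad m=\eps+y,\qquad \chi=y/m .
\]
Let $Z_0=y\pa_N$. Let $Z_1,\dots,Z_6$ be $G^s$ vector fields which, in the coordinates $(x',y)$ of the collar, are vector fields on $\pa D$ independent of $y$ (possibly zero). We choose them so that $Z_0,\dots,Z_6$ generate, over $G^s(\overline D)$, all $G^s$ fields tangent to the wall. They act on functions by differentiation, and on a vector field $X$ by
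\[
Z_iX=Z_i\cdot\na X-X\cdot\na Z_i+(\dv Z_i)X=\curl(X\times Z_i)+(\dv X)Z_i .
\]
This action preserves the conditions $\dv X=0$ and $X|_{\pa D}=0$. For a word $I=(i_1,\dots,i_j)$ we write $|I|=j$ and $Z^I=Z_{i_1}\cdots Z_{i_j}$. Given an exponent $\beta$ and a Banach space $\mathcal B$, set
\[
\|g\|_{\rho,\mathcal B}=\sup_{j\ge0}\ \frac{\rho^j}{j!^{\beta}}\max_{|I|=j}\|Z^Ig\|_{\mathcal B}.
\]

\begin{theorem}[Nonlinear stability]\label{thm.nl}
Let $v$ satisfy conditions {\rm(i)} and {\rm(ii)} of Assumption \ref{assume} below on $[0,T]$. Let $\beta=\frac32$ if {\rm(iii)} holds as well, and $\beta=\frac43$ otherwise. Assume $s\le\beta$.

{\rm(a)} For every $\rho_0>0$ there are $T_0\in(0,T]$ and $\rho_1,\alpha,C,\nu_0>0$ with the following property. Let $\nu\le\nu_0$, let $w_0$ be divergence-free and vanish on $\pa D$, and suppose that
\[
\mathcal D:=\|w_0\|_{\rho_0,H^2(D)}+\|r\|_{\rho_0,L^2((0,T)\times D)}\le\nu^{2\alpha+1}.
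\]
Then \eqref{pns} has a unique solution $w\in C([0,T_0];H^1_0)\cap L^2(0,T_0;H^2)$, and
\[
\|w\|_{L^\infty((0,T_0)\times D)}+\|w\|_{\rho_1,L^\infty(0,T_0;H^1)}\le C\nu^{-\alpha}\mathcal D .
\]

{\rm(b)} If $s<\beta$ and $\rho_0$ is large enough, one can take $T_0=T$.
\end{theorem}

In (b), $T$ is arbitrary. The condition on $\rho_0$ is met by all data in a Gevrey class of exponent less than $\beta$, whatever their radius.

We now list the hypotheses on $v$. Let $\cG$ be the algebra of functions $a(t,x)$, possibly depending on $\nu$, such that
\[
|Z^Ia|\le C^{|I|+1}|I|!^s\quad\text{on }[0,T]\times D\text{, for all }I,
\]
with $C$ independent of $\nu$. A vector or a matrix belongs to $\cG$ if its entries do.

\begin{assume}\label{assume}
The field $v$ is smooth on $[0,T]\times\overline D$ for each $\nu$. Uniformly in $\nu$:

\smallskip\noindent{\rm\bf(i) Incompressibility, no-slip and regularity:} $\dv v=0$, $\ v\in\chi\cG$, $\ N\cdot v\in y\chi\cG$.

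\smallskip\noindent{\rm\bf(ii) Concavity:} there are a function $W\ge0$ and a vector field $e$ such that
\[
\pa_N^2v+\nu^{-1}We\in m^{-1}\cG,\qquad W\in\nu m^{-2}\cG,\qquad|\pa_tW|\le C\nu m^{-2},\qquad e\in\cG,\qquad|\na e|\le C .
\]
{\rm\bf(iii) Strictness:} $\ \eps\chi|\na v|\le C(\sqrt W+\eps\chi)$.
\end{assume}

\begin{remark}[Meaning of the assumptions for Prandtl expansions]
Let $v$ be a divergence-free field of the form \eqref{expansion} that vanishes on the wall. Suppose that its terms are $G^s$ in $x$, or with respect to $x'$ and $Y\pa_Y$, and that the correctors and their derivatives decay rapidly in $Y$.

\smallskip\noindent{\bf i)} Condition (i) follows from the bounds on $v$ and $\eps\pa_yv$, and from integrating $\dv v=0$ in $y$.

\smallskip\noindent{\bf ii)} Condition (ii) says that $\pa_Y^2U=-W(t,x',Y)\,e(t,x')$ with $W\ge0$. Apart from the regularity of the two factors, this is exactly Rayleigh's criterion in every direction: no component $k\cdot\pa_Y^2U$ changes sign as $Y$ varies. Indeed, if two nonzero vectors are not positive multiples of each other, some linear form gives them opposite signs. The field $e$ may vanish, as it does at stagnation points.

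\smallskip\noindent{\bf iii)} Condition (iii) holds if $\min(1,Y)^2|\pa_YU|^2\le CW$. It allows exponential or Gaussian tails. It also allows $W$ to vanish at the wall like $Y$ (the Stokes profile) or like $Y^2$ (the Blasius profile).

\smallskip\noindent{\bf iv)} For planar layers, and for axisymmetric layers without swirl, the direction $e$ is automatic and (ii) is ordinary concavity. Two explicit examples have the profile $U=\operatorname{erf}\big(Y/(2\sqrt{1+t})\big)e$: a uniform stream along a pipe of arbitrary cross-section, and a rigid rotation inside a fixed circular cylinder. The second is the classical setting of G\"ortler vortices. In both cases the expansion is that of a heat equation and exists to all orders, so (b) applies for every $T$.
\end{remark}

The linear estimate is stated in norms with a decreasing radius. For $K\ge1$, $\rho>0$ and an integer $j_0\ge1$, set
\[
a_j=\rho^j\Big(\frac{j_0!}{(j+j_0)!}\Big)^{\beta},\qquad\gamma_j=K(j+j_0),\qquad
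\tn g_{\mathcal B}=\sup_{j\ge0}\ a_j\max_{|I|=j}\|e^{-\gamma_jt}Z^Ig\|_{\mathcal B}.
\]
Let $\cE=L^\infty(0,T_0;H^1)\cap L^2(0,T_0;H^2)$ and $\cF=L^2((0,T_0)\times D)$.

\begin{theorem}[Linear stability]\label{thm.lin}
Let $v,s,\beta$ be as in Theorem \ref{thm.nl}, and let $K$ be large enough. Suppose that either
\[
\text{\rm(a)}\ \ \rho=K^{-\frac14},\ \ T_0=\min(T,K^{-1}),\qquad\text{or}\qquad
\text{\rm(b)}\ \ s<\beta,\ \ \rho\ge K^{-\frac14}e^{KT},\ \ T_0=T .
\]
Then there are $j_0,\alpha,C,\nu_0$ such that for $\nu\le\nu_0$ the solution of \eqref{ps} satisfies
\[
\tn w_{\cE}\le C\nu^{-\alpha}\big(\|w_0\|_{\rho,H^2}+\tn f_{\cF}\big).
\]
\end{theorem}

\section{General strategy}

The unknowns that we estimate are $w$ and
\[
\omega=\curl w,\qquad\zeta=N\cdot w,\qquad q=N\cdot\Delta w .
\]
The first two subsections are heuristic and are not used in the proofs.

\subsection{The three-dimensional coupling}

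For a parallel flow over a flat wall, $q=\Delta\zeta$ solves the Orr--Sommerfeld equation
\[
(\pa_t+v\cdot\na-\nu\Delta)q+\nu^{-1}We\cdot\na\zeta=0 .
\]
Testing against $q/W$ removes the last term, because $\int\Delta\zeta\,e\cdot\na\zeta=0$. If the layer depends on $x'$, or if the wall is curved, this equation is no longer closed. It has a source containing one derivative of the whole vorticity, and lift-up makes this source large.

Consider a perturbation with frequency $\Lambda$ and growth rate $\gamma$. In suitable weighted norms we shall find
\[
w\ls\gamma^{-1}\na\zeta\ \ \text{(lift-up)},\qquad\omega\ls\Lambda\gamma^{-1}w\ \ \text{(stretching)},\qquad\na\zeta\ls q\ls\Lambda\gamma^{-1}\omega\ \ \text{(feedback)}.
\]
The product of the three factors is $\Lambda^2/\gamma^3$. It is small precisely when $\gamma\gg\Lambda^{2/3}$, which is the Tollmien--Schlichting threshold. The vorticity has to carry the same weight $W^{-1/2}$ as $q$, and this is where (iii) enters. Without (iii) one more factor $\Lambda/\gamma$ is lost, which leads to the exponent $\frac43$.

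\subsection{The no-slip condition}

The function $q$ satisfies no boundary condition. In \cite{GMM2}, an artificial condition is imposed first and then corrected by iteration. We use instead a weight that vanishes quadratically at the wall. The resulting errors come from the viscous sublayer $y\ls\eps\gamma^{-1/2}$. As long as $\gamma\ls1/\eps$, tangential derivatives are negligible there. Thus $q$ solves a one-dimensional heat equation, and the no-slip condition provides the missing datum $\int q\,dy$. For $\gamma\gg1/\eps$ the usual energy estimate is enough. None of these steps depends on the shape of $D$.

\subsection{Parameters and commutators}\label{sec.param}

Until Section \ref{sec.lin} we study \eqref{ps} on an interval $(0,\tau)$ with $\tau\le1/K$ and $w_0=0$. We assume
\begin{equation}\label{radius}
\rho\ge K^{-\frac14},\qquad4C_0\rho\,i^{s-1}\le(j_0+i)^{\beta-1}\quad\text{for all }i\ge1,
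\end{equation}
where $C_0$ is the constant of Lemma \ref{lem.rule} below. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2((0,\tau)\times D)$, and $\|\cdot\|_{y<\ell}$ for the norm restricted to $\{y<\ell\}$.

There is one more large parameter $M$. We choose $M$, $K$, $j_0$ and $1/\nu$ large, in this order. \emph{The constants in $\ls$ depend only on $D$ and on Assumption \ref{assume}.} Set $\iota=0$ if $\beta=\frac32$ and $\iota=1$ if $\beta=\frac43$, so that $(2+\iota)(\beta-1)=1$. Put
\[
\kappa=K^{-\frac12},\qquad\theta=K^{-\frac14},\qquad j_1=\lceil1/\eps\rceil ,
\]
and take $K$ so large that $M\theta\le1$. The following quantities depend on $j$, and we omit this index when possible:
\[
\gamma=K(j+j_0),\qquad\Lambda=\frac{(j+j_0)^\beta}{\rho},\qquad\delta=\gamma^{-\frac12},\qquad\sigma=\frac{\kappa\gamma}{\Lambda},\qquad R=M\eps\delta .
\]
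Thus $a_j=a_{j-1}/\Lambda_j$ and $\kappa\sigma=(j+j_0)/\Lambda$. For $j_0$ large and $\eps\le1/j_0$ we have
\begin{equation}\label{small}
\kappa,\ \ \delta^{\frac12},\ \ \sigma,\ \ \delta^{-\frac12}\sigma,\ \ \frac\delta\sigma,\ \ \frac{\delta^2}{\sigma^{2+\iota}}\ \le\ \theta\quad\text{for all }j,\qquad\eps\delta\Lambda\ls\theta\quad\text{for }j\le2j_1 .
\end{equation}
Indeed, $\delta^{-\frac12}\sigma=K^{\frac34}\rho(j+j_0)^{\frac54-\beta}$, $\ \delta^2\sigma^{-2-\iota}=K^{-1}(K^{\frac12}\rho)^{-2-\iota}\le K^{-\frac32}$, and $\eps\delta\Lambda\le\theta\eps(j+j_0)$.

For $|I|=j$ we set $g^I=e^{-\gamma_jt}Z^Ig$. If $L$ is a differential operator in $x$, acting on functions or on vector fields, the Leibniz rule gives
\[
(Lg)^I=Lg^I+[L]^Ig,\qquad[L]^Ig:=e^{-\gamma_jt}\sum_{\emptyset\ne J\subset I}(\ad^JL)\,Z^{I\setminus J}g .
\]
Here $J$ runs over the subwords of $I$, and $\ad^JL$ is the iterated commutator with the letters of $J$. Let $\mu$ be a product of powers of $y$, $m$ and $\eps$. We denote by $\mu\cZ^n$ the class of operators $\sum_{|I|\le n}c_IZ^I$ with $c_I\in\mu\cG$. A sequence $(\lambda_j)$ of positive numbers, weights or seminorms is called \emph{slow} if $\lambda_j\ls(1+|i-j|)^C\lambda_i$ for all $i,j$. Finally, let $d_j=2^{-(j-j_1)_+}$.

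\begin{lemma}\label{lem.rule}
{\rm(1)} If $L\in\mu\cZ^n$, then $\ad^JL=\sum_{|I'|\le n}c_{I'}Z^{I'}$ with $|c_{I'}|\ls\mu\,C_0^{|J|}|J|!^s$. If $L$ has coefficients in $G^s(\overline D)$, then $\ad^JL$ has at most the same order, and its coefficients are $\ls C_0^{|J|}|J|!^s$ in $C^1(\overline D)$. We fix one $C_0$ for the finitely many operators used below.

{\rm(2)} Let $k,n\le3$, and let $E_i$ be a constant multiple of $1/a_i$ or of $1/(a_id_i)$. Let $(\lambda_i)$ be a slow sequence of numbers and $(\mathcal N_i)$ a slow sequence of seminorms of type $L^2$ or $L^\infty$ in time. Suppose that $\mathcal N_i(g^{I'})\ls\lambda_iE_i$ whenever $|I'|=i\le j+n-k$. Then, for $|I|=j$,
\[
\sum_{J\subset I,\ |J|\ge k}C_0^{|J|}|J|!^s\max_{|I'|\le j-|J|+n}\mathcal N_j\big(e^{-\gamma_jt}Z^{I'}g\big)\ls\lambda_j\,\Lambda^n(\kappa\sigma)^kE_j .
\]
\end{lemma}

The proof is in the appendix. In short, \emph{each conormal derivative costs a factor $\Lambda$, and each commutation gains a factor $\kappa\sigma$}. We use this rule, together with $\sigma\Lambda=\kappa\gamma$ and \eqref{small}, without further mention.

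\section{Velocity and vorticity estimates}

Let $\cH=\pa_t+v\cdot\na-\nu\Delta$, $\ \Omega=\curl v$ and $\nat=\na-N\pa_N$. Both $\nat$ and $y\na$ belong to $\cZ^1$. So does
\[
\cT X:=N\cdot\curl X=N\cdot(\nat\times X).
\]
We have $\Omega=N\times\pa_Nv+\nat\times v$. Hence (i) gives
\begin{equation}\label{classes}
\nat v\in\chi\cG,\qquad N\cdot\Omega\in\chi\cG,\qquad\na v\in m^{-1}\cG,\qquad v\cdot\na\in\chi\cZ^1,\qquad\Omega\cdot\na\in m^{-1}\cZ^1 .
\end{equation}
Since $w\cdot\na=w\cdot\nat+\zeta\pa_N$, conditions (i) and (ii) also give, with coefficients $c_i\in\cG$,
\begin{equation}\label{stretch}
w\cdot\na v=c_1w+m^{-1}c_2\zeta,\qquad w\cdot\na\Omega=-\nu^{-1}W\zeta\,N\times e+m^{-1}c_3w .
\end{equation}

\subsection{Weights and norms}

We use the weight $\vartheta$ for $\omega$ and the weight $\varpi$ for $q$, where
\[
b_0=\Big(1+\frac y{\eps\sigma}\Big)^{-2},\qquad b=W+b_0,\qquad\varphi=\frac{y^2}{y^2+\eps\delta^{1/2}R},\qquad\vartheta=\frac{\eps\chi}{\sqrt b},\qquad\varpi=\frac{\eps\varphi}{\sqrt b}.
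\]
These are slow in $j$. We have $\sigma\eps/m\le\sqrt b\ls\eps/m$, and $b\approx1$ for $y\le2\eps\sigma$. Since $M\theta\le1$, we also have $R\le\eps\sigma$ and $R\le\eps\delta^{1/2}$. Therefore
\begin{gather}
y\ls\vartheta\le\frac y\sigma,\qquad\varpi\le\frac m\sigma,\qquad\chi\varpi\le\vartheta,\qquad\varpi+\frac{\eps\vartheta}y\ls\eps+\frac\vartheta\sigma,\label{w1}\\
\frac1\varpi\ls\frac1m+\frac{\delta^{1/2}R}{y^2},\qquad\frac{1-\varphi^2}\varpi\ls\frac{\delta^{1/2}R}{y^2},\qquad\varpi\approx\frac{y^2}{\delta^{1/2}R}\ \text{ for }y\le2R .\label{w2}
\end{gather}
For the last bound in \eqref{w1}, treat $y\le\eps\sigma$ and $y\ge\eps\sigma$ separately.

\begin{lemma}\label{lem.energy}
We have $|Z_iW|\ls(\eps/m)\sqrt W$. Moreover, let $\mu\in\{\vartheta,\varpi\}$, and let $g$ be a smooth solution of $(\cH+\gamma)g=S+\nu\dv S'$ with $g|_{t=0}=0$. Then
\[
\gamma\|\mu g\|^2+\nu\|\mu\na g\|^2\ls|\langle S,\mu^2g\rangle|+\nu\|\mu S'\|^2+\nu\|\mu g/y\|^2 .
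\]
\end{lemma}

\begin{proof}
The function $\widetilde W=m^2W/\nu$ is nonnegative and belongs to $\cG$. Its second derivative along the orbits of the complete field $Z_i$ is bounded. By Taylor's formula $|Z_i\widetilde W|^2\ls\widetilde W$ (Glaeser's inequality), and the first claim follows.

As $\sqrt W\le b/\sqrt{b_0}$, we deduce $|\na\mu|\ls\mu\big(y^{-1}+(\eps\sigma)^{-1}\big)$. Also $|(\pa_t+v\cdot\na)W|\ls\nu m^{-2}\le\sigma^{-2}b$, so $|(\pa_t+v\cdot\na)\mu|\ls\sigma^{-2}\mu$. Multiply the equation by $\mu^2g$ and integrate by parts. There is no boundary term, because $\mu$ vanishes on the wall. This gives the claim up to a term $\sigma^{-2}\|\mu g\|^2\le\theta^2\gamma\|\mu g\|^2$, which is absorbed.
\end{proof}

We define the following quantities, a maximum over $|I|=j$ being understood:
\begin{align*}
A_j&=\gamma\|w^I\|+\eps\gamma^{\frac12}\|\na w^I\|,&
P_j&=\nu\|w^I\|_{L^2H^2}+\|\na p^I\|,\\
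O_j&=\sigma^{1+\iota}\big(\gamma\|\vartheta\omega^I\|+\eps\gamma^{\frac12}\|\vartheta\na\omega^I\|\big),&
Q_j&=\|\varpi q^I\|+\eps\delta\|\varpi\na q^I\|,\\
G_j&=\sup_{\ell\ge R}\,(1+\eps/\ell)^{\frac12}\|\na\zeta^I\|_{y<\ell},&
B_j&=\|(R/y)\varpi q^I\| .
\end{align*}
Fix any integer $j_2\ge2j_1+5$ and set
\[
\cX=\max\Big\{\max_{j\le j_2}a_jA_j,\ \ \max_{j<j_2}a_j\sigma_jP_j,\ \ \max_{j\le2j_1+2}a_jd_j(O_j+Q_j+G_j+B_j)\Big\},
\]
\[
E_j=\cX/a_j,\qquad E_j'=E_j/d_j\ \ge E_j .
\]
We aim at a bound on $\cX$ that does not depend on $j_2$. Only words of length at most $j_2$ will be applied to $f$, so we truncate the norm $\tn f_\cF$ at that order. By density we may then assume $f\in C_c^\infty((0,\tau)\times D)$. In this case $w$ and $p$ are smooth, they vanish near $t=0$, and $\cX<\infty$.

We write $F_j$ for any quantity of the form $C'\nu^{-\alpha_0}\tn f_\cF/a_j$. Here $\alpha_0$ is an absolute constant, and $C'$ may depend on $M,K,\rho,j_0$. For $j\le2j_1+2$, the parameters $\Lambda$, $1/\sigma$, $1/\delta$, $1/R$ and the function $\varpi/y$ are bounded by $C'$ times a fixed power of $1/\nu$.

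\subsection{Estimate for the velocity}

We recall the standard maximal regularity of the Stokes system \cite{Sohr}. If $(\pa_t+\gamma-\nu\Delta)u+\na\pi=S$, $\dv u=0$, $u|_{\pa D}=0$ and $u|_{t=0}=0$, then
\begin{equation}\label{stokes}
\nu\|u\|_{L^2H^2}+\|\na\pi\|+\eps\|u\|_{L^\infty H^1}\ls\|S\| .
\end{equation}
Testing against the Stokes operator applied to $\nu u$ shows that the constant does not depend on $\nu$ or on $\gamma\ge0$.

\begin{proposition}\label{prop.A}
For $j\le j_2$, $\ A_j\ls\mathbf 1_{j\le j_1}G_j+\theta E_j+F_j$. For $j<j_2$, $\ \sigma P_j\ls\theta E_j+F_j$.
\end{proposition}

\begin{proof}
For $j\le j_1$, Hardy's inequality gives $\|\zeta^I/m\|\ls G_j\le E_j$. For $j>j_1$,
\[
\|\zeta^I/m\|\le\eps^{-1}\|\zeta^I\|\ls E_j/(\eps\gamma)\le E_j/K .
\]
By \eqref{stretch}, it follows that $\|(w\cdot\na v)^I\|\ls\mathbf 1_{j\le j_1}G_j+\theta E_j$.

The field $w^I$ is divergence-free, vanishes on the wall, and solves
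\begin{equation}\label{eq.wI}
(\pa_t+\gamma-\nu\Delta)w^I+\na p^I=f^I-(v\cdot\na w+w\cdot\na v)^I+\nu[\Delta]^Iw-[\na]^Ip .
\end{equation}
The operators $\ad^J\na$ annihilate constants, so they involve only the gradient of the pressure. As $P_i\le E_i/\sigma_i$ for $i<j$, the last two terms have norm $\ls\kappa E_j$. Moreover $\|[v\cdot\na]^Iw\|\ls\kappa\sigma\Lambda\gamma^{-1}E_j=\kappa^2E_j$. We test \eqref{eq.wI} against $w^I$. The terms $v\cdot\na w^I$ and $\na p^I$ drop out, and the bound on $A_j$ follows.

For $j<j_2$ we have $\|(v\cdot\na w)^I\|\ls\Lambda\gamma^{-1}E_j=\kappa\sigma^{-1}E_j$. Then \eqref{stokes} gives $\sigma P_j\ls(\kappa+\sigma)E_j+F_j$.
\end{proof}

\subsection{Estimate for the vorticity}

\begin{proposition}\label{prop.O}
For $j\le2j_1$, $\ O_j\ls G_j+\theta E_j'+F_j$.
\end{proposition}

\begin{proof}
The vorticity solves
\begin{equation}\label{eq.vort}
\cH\omega=\omega\cdot\na v+\Omega\cdot\na w-w\cdot\na\Omega+\curl f .
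\end{equation}
Since $N\cdot\omega=\cT w$, we can write
\[
\omega\cdot\na v+\Omega\cdot\na w=\omega\cdot\nat v+Lw,\qquad Lw:=(\cT w)\pa_Nv+\Omega\cdot\na w,\qquad L\in m^{-1}\cZ^1 .
\]
Now $(\cH+\gamma)\omega^I=(\cH\omega)^I-[v\cdot\na]^I\omega+\nu[\Delta]^I\omega$. We put the second order part of the last term in the form $\nu\dv S'$ and call the rest $S$. By Lemma \ref{lem.energy},
\[
O_j\ls\sigma^{1+\iota}\|\vartheta S\|+\sigma^{1+\iota}\eps\gamma^{\frac12}\big(\|\vartheta S'\|+\|\vartheta\omega^I/y\|\big).
\]
By \eqref{w1}, the term with $\vartheta\omega^I/y$ is $\ls(\delta/\sigma)O_j+\sigma\eps\gamma^{\frac12}\|\omega^I\|\ls\theta E_j'$. The viscous commutator contributes $\kappa\sigma E_j'$. The transport commutator contributes $\kappa\sigma\Lambda\gamma^{-1}E_j'=\kappa^2E_j'$, and $\omega\cdot\nat v$ contributes $\gamma^{-1}E_j'$.

For the other terms we use $\sigma\vartheta\le y$. By \eqref{stretch}, $\|y(w\cdot\na\Omega)^I\|\ls G_j+\theta E_j'$. Further, $\|y(\curl f)^I\|\ls F_j$ and $\|y[L]^Iw\|\ls\kappa^2E_j$. Only $Lw^I$ remains.

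If $\iota=1$, then $\sigma^2\|\vartheta Lw^I\|\ls\sigma\Lambda\gamma^{-1}E_j=\kappa E_j$.

If $\iota=0$, condition (iii) gives $\sigma\vartheta|\na v|\ls\sigma+y$. As $N\cdot\Omega$ is bounded, $|Lw^I|\ls|\na v||\nat w^I|+|\na w^I|$. Hence
\[
\sigma\|\vartheta Lw^I\|\ls\sigma\|\nat w^I\|+\|y\na w^I\|\ls\kappa E_j+\|y\na w^I\| .
\]
The identity $\|\na X\|^2=\|\curl X\|^2+\|\dv X\|^2$, applied to $X=yw^I$, finally yields
\[
\|y\na w^I\|\ls\|y\omega^I\|+\|y[\curl]^Iw\|+\|w^I\|\ls\big((\sigma\gamma)^{-1}+\kappa^2+\gamma^{-1}\big)E_j'\ls\theta E_j' .\qedhere
\]
\end{proof}

\begin{remark}
Condition (iii) is used nowhere else. For planar flows $\omega\cdot\na v=\Omega\cdot\na w=0$. So the proof also gives the exponent $\frac32$ for the two-dimensional problem in any bounded $G^s$ domain, under (i) and (ii) alone.
\end{remark}

\section{Orr--Sommerfeld estimate}

Throughout this section $j\le2j_1$. Both $\zeta$ and $\na\zeta$ vanish on the wall, and so do $\zeta^I$ and $\na\zeta^I$.

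\subsection{The equation for the normal velocity}

Let $L_3X=2\sum_{i,k}\pa_kN_i\,\pa_kX_i+\Delta N\cdot X$, so that $\Delta(N\cdot X)=N\cdot\Delta X+L_3X$. This operator has $G^s$ coefficients. It belongs to $\cZ^1$, because $\pa_NN=0$ in the collar. Let $\tilde e=(N\times e)\times N$. This field is orthogonal to $N$, so $\tilde e\cdot\na\in\cZ^1$.

\begin{lemma}\label{lem.OS}
There are $L_1,L_2\in\cZ^1$ and $c\in\cG$ such that
\begin{gather}
\cH q+\nu^{-1}W\tilde e\cdot\na\zeta=\chi L_1\omega+m^{-1}L_2w+m^{-2}c\,\zeta-\nu L_3\Delta w-\cT\curl f,\label{OS}\\
\Delta\zeta=q+L_3w .\label{poisson}
\end{gather}
\end{lemma}

\begin{proof}
Identity \eqref{poisson} is the definition of $L_3$. Since $q=-\cT\omega$, we apply $-\cT$ to \eqref{eq.vort}. We have $-\cT\Delta\omega=\Delta q-L_3\Delta w$, and $[\cT,v\cdot\na]\in\chi\cZ^1$ by \eqref{classes}. For the other terms we use
\[
\cT(gX)=g\,\cT X+(X\times N)\cdot\na g .
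\]
Let $\eta=\cT w=N\cdot\omega$. Modulo terms in $\chi\cZ^1\omega+m^{-1}\cZ^1w$, \eqref{classes} gives
\[
\cT(\omega\cdot\na v)\equiv\cT(\eta\,\pa_Nv)\equiv(\pa_Nv\times N)\cdot\na\eta,\qquad\cT(\Omega\cdot\na w)\equiv\Omega\cdot\na\eta .
\]
The large parts of these two terms cancel, and their sum is $(\nat\times v)\cdot\na\eta$. From $\dv\omega=0$ we get $\pa_N\eta=-\nat\cdot\omega+\pa_NN\cdot\omega$. Hence $\na\eta\in\cZ^1\omega$, and the sum lies in $\chi\cZ^1\omega$. Finally, by \eqref{stretch},
\[
\cT(w\cdot\na\Omega)\equiv-\nu^{-1}W\tilde e\cdot\na\zeta-\zeta\,\cT(\nu^{-1}WN\times e),
\]
and the last coefficient belongs to $m^{-2}\cG$.
\end{proof}

\begin{proposition}\label{prop.G}
We have $\Delta\zeta^I=q^I+\varrho$, where $\|\varrho\|_{L^2H^{-1}}\ls(\gamma^{-1}+\kappa\sigma)E_j'$. Moreover,
\[
G_j\ls Q_j+M^{-\frac12}B_j+\theta E_j' .
\]
\end{proposition}

\begin{proof}
The first claim holds with $\varrho=(L_3w)^I-[\Delta]^I\zeta$. Let $\Delta^{-1}$ be the Dirichlet inverse. By Hardy's inequality, $\|\na\Delta^{-1}g\|\ls\|yg\|$. The factor $(1+\eps/\ell)^{1/2}$ in $G_j$ is $\ls(M\delta)^{-1/2}$. Thus $\varrho$ contributes $\delta^{-\frac12}(\gamma^{-1}+\kappa\sigma)E_j'\ls\theta E_j'$. By \eqref{w2}, the part $q^I\mathbf 1_{y<R}$ contributes
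\[
(M\delta)^{-\frac12}\|yq^I\|_{y<R}\ls M^{-\frac12}B_j .
\]

For $y\ge R$, \eqref{w2} gives $y\ls\varpi$, so $\|\na\Delta^{-1}(q^I\mathbf 1_{y\ge R})\|\ls Q_j$. For the local bound, let $\ell_i=2^iR$ and $q_i=q^I\mathbf 1_{\ell_i\le y<2\ell_i}$. The field $g_i=\na\Delta^{-1}q_i$ satisfies $\|g_i\|\ls\ell_i\|q_i\|$ and $\|g_i\|_{L^2H^1}\ls\|q_i\|$. The trace inequality gives $\|g_i\|_{y<\ell}^2\ls\ell\,\|g_i\|\,\|g_i\|_{L^2H^1}$. Using \eqref{w2} again,
\[
\Big(\frac\eps\ell\Big)^{\frac12}\sum_{i\ge0}\|g_i\|_{y<\ell}\ls\sum_{i\ge0}(\eps\ell_i)^{\frac12}\Big(\frac1{\eps+\ell_i}+\frac{\delta^{1/2}R}{\ell_i^2}\Big)Q_j\ls(1+M^{-\frac12})Q_j .\qedhere
\]
\end{proof}

\subsection{The weighted estimate}

\begin{proposition}\label{prop.Q}
We have $Q_j\ls M^{-1}B_j+(M\theta)^{\frac12}E_j'+F_j$.
\end{proposition}

\begin{proof}
Apply $e^{-\gamma t}Z^I$ to \eqref{OS}, and write the result as
\[
(\cH+\gamma)q^I=-\nu^{-1}W\tilde e\cdot\na\zeta^I+S+\nu\dv S' .
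\]
The divergence collects the top order parts of $\nu[\Delta]^Iq$ and $-\nu(L_3\Delta w)^I$. Since $\eps\delta=R/M$, Lemma \ref{lem.energy} gives
\[
Q_j\ls\gamma^{-\frac12}|\Sigma|^{\frac12}+\gamma^{-1}\|\varpi S\|+\eps\delta\|\varpi S'\|+M^{-1}B_j,\qquad\Sigma:=\big\langle\varphi^2b^{-1}Wq^I,\ \tilde e\cdot\na\zeta^I\big\rangle .
\]

\emph{The sources.} As $\cT\curl\in y^{-1}\cZ^2$, the force contributes $F_j$. The contributions of the other terms to $\gamma^{-1}\|\varpi S\|+\eps\delta\|\varpi S'\|$ are listed below. For the terms in $\zeta$ we also use Hardy's inequality.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{term}&\text{bound on the weight}&\text{contribution}/E_j'\\\hline
{[v\cdot\na]^Iq}&&\gamma^{-1}\kappa\sigma\Lambda=\kappa^2\\
\nu[\Delta]^Iq&&\kappa\sigma\\
{[\nu^{-1}W\tilde e\cdot\na]^I\zeta},\ \ |J|=1&\nu^{-1}(|Z_iW|+W)\varpi\ls m^{-1}&\gamma^{-1}\kappa\sigma\Lambda=\kappa^2\\
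{[\nu^{-1}W\tilde e\cdot\na]^I\zeta},\ \ |J|\ge2&\varpi\le m/\sigma&(\gamma\sigma)^{-1}(\kappa\sigma)^2\Lambda=\kappa^3\\
(\chi L_1\omega)^I&\chi\varpi\le\vartheta&\gamma^{-2}\Lambda\sigma^{-1-\iota}=\kappa\delta^2\sigma^{-2-\iota}\\
(m^{-1}L_2w)^I&\varpi\le m/\sigma&\gamma^{-2}\Lambda\sigma^{-1}=\kappa\delta^2\sigma^{-2}\\
(m^{-2}c\,\zeta)^I&\varpi\le m/\sigma&\delta^2\sigma^{-1}\\
\nu(L_3\Delta w)^I&\varpi\ls\vartheta/\sigma+\eps&\delta^2\sigma^{-2-\iota}+\delta\sigma^{-1}
\end{array}
\]
The third line uses the first claim of Lemma \ref{lem.energy}. In the last line, $\Delta w=-\curl\omega$ is bounded through the $O_i$ when it carries the weight $\vartheta/\sigma$, and through the $P_i$ when it carries the weight $\eps$. Every entry of the last column is $\ls\theta$.

\emph{The term $\Sigma$.} We write $\varphi^2W/b=1-(1-\varphi^2)-\varphi^2b_0/b$, and accordingly $\Sigma=\Sigma_1-\Sigma_2-\Sigma_3$. The function $z=\tilde e\cdot\na\zeta^I$ vanishes on the wall. By the definition of $G_{j+1}$ and Hardy's inequality,
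\begin{equation}\label{z}
\|\na z\|+\|z/y\|\ls\Lambda E_j',\qquad\|z/y\|_{y<\ell}\ls(\ell/\eps)^{\frac12}\Lambda E_j'\quad\text{for }\ell\ge R .
\end{equation}
Since $\na\zeta^I$ vanishes on the wall and $\na\tilde e$ is bounded, two integrations by parts give $|\langle\Delta\zeta^I,z\rangle|\ls\|\na\zeta^I\|^2$. With Proposition \ref{prop.G},
\[
|\Sigma_1|=|\langle\Delta\zeta^I-\varrho,z\rangle|\ls\big(1+(\gamma^{-1}+\kappa\sigma)\Lambda\big)E_j'^2\ls\theta\gamma E_j'^2 .
\]
Next, $\|(1+R/y)\varpi q^I\|\le E_j'$. By \eqref{w2}, and \eqref{z} with $\ell=2^iR$,
\[
|\Sigma_2|\ls\delta^{\frac12}E_j'\,\Big\|\frac{R\,z}{y(y+R)}\Big\|\ls\delta^{\frac12}\sum_{i\ge0}2^{-i}(2^iM\delta)^{\frac12}\Lambda E_j'^2\ls M^{\frac12}\kappa\frac\delta\sigma\,\gamma E_j'^2 .
\]
Finally $\varphi^2b_0/b\le\eps^{-1}\varpi\sqrt{b_0}\le\sigma\varpi/y$, so $|\Sigma_3|\ls\sigma\Lambda E_j'^2=\kappa\gamma E_j'^2$. Altogether $|\Sigma|\ls M\theta\gamma E_j'^2$.
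\end{proof}

\subsection{The viscous sublayer}

\begin{proposition}\label{prop.B}
We have $B_j\ls Q_j+G_j+M^3\theta E_j'+F_j$.
\end{proposition}

\begin{proof}
The region $y\ge R$ contributes at most $Q_j$. By \eqref{w2}, it remains to bound $\delta^{-\frac12}\|yq^I\|_{y<R}$. We work in the coordinates $(x',y)$. There $Z_1,\dots,Z_6$ commute with $\pa_y$ and with $Z_0$, and $\Delta=\pa_y^2+c_4\pa_y+L_4$ with $c_4\in G^s$ and $L_4\in\cZ^2$.

Suppose first that $I$ contains the letter $0$. Then $q^I=e^{-Kt}y\pa_yq^{I'}$ with $|I'|=j-1$, and
\[
\delta^{-\frac12}\|yq^I\|_{y<R}\ls R\|\varpi\na q^{I'}\|\ls MQ_{j-1}\le M\Lambda^{-1}E_j'\le M\theta E_j' .
\]
From now on $I$ does not contain $0$, so $Z^I$ commutes with $\pa_y$.

\emph{Step 1: a one-dimensional equation.} We rewrite \eqref{OS} as $(\pa_t-\nu\pa_y^2)q=S+\pa_yS'$, with $S'=\nu c_4q$. We claim that
\begin{equation}\label{wall.source}
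\delta^{\frac32}\big(\|yS^I\|_{y<2R}+\|S'^I\|_{y<2R}\big)\ls M^2\theta E_j'+F_j .
\end{equation}
For $y<2R$ we have
\[
\chi\ls M\delta,\qquad y\ls\delta^{\frac12}(R/y)\varpi,\qquad y\chi\ls M\delta\,\vartheta,\qquad y/m^2\ls(M\delta)^2/y .
\]
The force contributes $F_j$. The other contributions to the left side of \eqref{wall.source} are as follows, and this proves the claim.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{term}&\text{controlled by}&\text{contribution}/E_j'\\\hline
\chi\cZ^1q&B&M\delta^3\Lambda=M\kappa\,\delta/\sigma\\
\nu\cZ^2q&B&(\eps\delta\Lambda)^2\\
m^{-2}\cZ^1\zeta&G&M^2\delta^{7/2}\Lambda=M^2\kappa\,\delta^{3/2}/\sigma\\
\chi\cZ^1\omega&O&M\delta^{9/2}\Lambda\sigma^{-1-\iota}=M\kappa\,\delta^{5/2}\sigma^{-2-\iota}\\
m^{-1}\cZ^1w&A&M\delta^{9/2}\Lambda=M\kappa\,\delta^{5/2}/\sigma\\
\nu\cZ^1\Delta w&P&M(\eps\delta\Lambda)\,\delta^{3/2}/\sigma\\
S'=\nu c_4N\cdot\Delta w&P&\delta^{3/2}/\sigma
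\end{array}
\]

\emph{Step 2: the boundary datum.} Let $\psi(y)$ be a cut-off at scale $R$, equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$. Set
\[
g=\int_y^\infty\psi q^I\,dy',\qquad h=g|_{y=0}.
\]
By \eqref{poisson}, $q=\pa_y^2\zeta+c_4\pa_y\zeta+L_4\zeta-L_3w$. As $\pa_y\zeta^I$ vanishes on the wall, $\int_0^\infty\psi\,\pa_y^2\zeta^Idy=-\int_0^\infty\psi'\pa_y\zeta^Idy$. Taking the $L^2$ norm in $(t,x')$,
\[
\eps^{\frac12}\|h\|\ls(\eps/R)^{\frac12}\|\pa_y\zeta^I\|_{y<2R}+(\eps R)^{\frac12}\|(c_4\pa_y\zeta+L_4\zeta-L_3w)^I\|_{y<2R}.
\]
The first term is $\ls G_j$. Poincar\'e's inequality gives $\|(L_4\zeta)^I\|_{y<2R}\ls R(R/\eps)^{\frac12}\Lambda^2E_j'$. Therefore
\begin{equation}\label{wall.h}
\eps^{\frac12}\|h\|\ls G_j+\big((R\Lambda)^2+(\eps R)^{\frac12}(1+\Lambda\delta^2)\big)E_j'\ls G_j+M^2\theta E_j' .
\end{equation}

\emph{Step 3: the heat equation.} We have
\[
(\pa_t+\gamma-\nu\pa_y^2)(\psi q^I)=\psi S^I-\psi'S'^I+\nu\psi''q^I+\pa_y\big(\psi S'^I-2\nu\psi'q^I\big).
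\]
We integrate from $y$ to $\infty$ and use Hardy's inequality $\|\int_y^\infty F\|\le2\|yF\|$. This gives $(\pa_t+\gamma-\nu\pa_y^2)g=S_1$, with
\[
\|S_1\|\ls\|yS^I\|_{y<2R}+\|S'^I\|_{y<2R}+\nu R^{-1}\|q^I\|_{R<y<2R}.
\]
By \eqref{w2}, the last term is $\ls M^{-2}\delta^{-\frac32}Q_j$.

Split $g=g_1+g_2$. Both parts have zero initial data. The first has source $S_1$ and vanishes at $y=0$, while the second has no source and equals $h$ at $y=0$. The energy estimate gives $\eps\gamma^{\frac12}\|\pa_yg_1\|\ls\|S_1\|$, so $\|y\pa_yg_1\|_{y<R}\ls M\delta^2\|S_1\|$.

For $g_2$, extend $h$ by zero outside $(0,\tau)$ and take the Fourier transform in time. Then $\hat g_2=\hat h\,e^{-\lambda y}$, where $\lambda=\sqrt{(\gamma+i\xi)/\nu}$ satisfies $\sqrt2\operatorname{Re}\lambda\ge|\lambda|\ge(\eps\delta)^{-1}$. By Plancherel's theorem, $\|y\pa_yg_2\|\ls(\eps\delta)^{\frac12}\|h\|$.

Since $q^I=-\pa_yg$ for $y<R$, we obtain
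\[
\delta^{-\frac12}\|yq^I\|_{y<R}\ls\eps^{\frac12}\|h\|+M\delta^{\frac32}\|S_1\| .
\]
We conclude by \eqref{wall.source} and \eqref{wall.h}.
\end{proof}

\section{Full estimate for the linearized system}\label{sec.lin}

We now prove Theorem \ref{thm.lin}.

\emph{Step 1: the bound on $\cX$.} For $j\le2j_1$, Propositions \ref{prop.G}, \ref{prop.Q} and \ref{prop.B} give
\[
Q_j+G_j+B_j\ls M^{-\frac12}B_j+M^3\theta^{\frac12}E_j'+F_j .
\]
We fix $M$ so that the first term on the right is absorbed, and let the constants depend on this choice. With Proposition \ref{prop.O},
\[
O_j+Q_j+G_j+B_j\ls\theta^{\frac12}E_j'+F_j\qquad(j\le2j_1).
\]
As $E_j'=E_j$ for $j\le j_1$, Proposition \ref{prop.A} then bounds $A_j$ and $\sigma P_j$ by $\theta^{\frac12}E_j+F_j$, up to a constant, for all the indices that occur in $\cX$.

It remains to treat $O_j+Q_j+G_j+B_j$ for $j=2j_1+1$ and $j=2j_1+2$. Up to fixed powers of $1/\nu$, the weights $\vartheta$ and $\varpi$ are bounded by $y$ and $y^2$. Since $y\na\in\cZ^1$, these four quantities involve only terms $\|w^{I'}/y\|\ls\|\na w^{I'}\|$ with $|I'|\le j+3\le j_2$. They are therefore bounded by
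\[
C'\nu^{-\alpha_0}E_j\le C'\nu^{-\alpha_0}2^{-1/\eps}E_j'\le\theta E_j'
\]
for small $\nu$. This is the purpose of the factors $d_j$.

We have shown that $\cX\ls\theta^{\frac12}\cX+C'\nu^{-\alpha_0}\tn f_\cF$. Hence, for $K$ above a threshold that does not depend on $\rho$,
\[
\cX\le C'\nu^{-\alpha_0}\tn f_\cF .
\]

\emph{Step 2: the strong norm.} Return to \eqref{eq.wI} and let $\mathcal Y=\max_{j<j_2}a_jP_j$. By the bound on $\na w^I$ contained in $A_j$, we have $\|(v\cdot\na w+w\cdot\na v)^I\|\ls\eps^{-1}E_j$. The two commutators in \eqref{eq.wI} are $\ls\kappa\sigma\mathcal Y/a_j$. By \eqref{stokes},
\[
\mathcal Y+\eps\max_{j<j_2}a_j\max_{|I|=j}\|w^I\|_{L^\infty H^1}\ls\tn f_\cF+\eps^{-1}\cX+\theta\mathcal Y .
\]
We absorb the last term and let $j_2\to\infty$. Under \eqref{radius}, with $w_0=0$, on any interval of length at most $1/K$, we obtain
\begin{equation}\label{short}
\tn w_\cE\le C'\nu^{-\alpha_0-2}\tn f_\cF .
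\end{equation}
In case (a), \eqref{radius} holds as soon as $4C_0K^{-1/4}\le1$. This proves (a) for $w_0=0$.

\emph{Step 3: long times.} In case (b), let $t_k=k/(2K)$. Up to a constant factor, the weights $a_je^{-\gamma_jt}$ on $(t_k,t_{k+2})\cap(0,T)$ are those associated with the initial time $t_k$ and the radius $\rho e^{-Kt_k}\ge K^{-1/4}$. Since $s<\beta$, one large $j_0$ makes \eqref{radius} and \eqref{small} true for all these radii.

For $k\ge1$, let $\psi_k(t)$ be smooth, equal to $0$ for $t\le t_k$ and to $1$ for $t\ge t_{k+1}$. The field $\psi_kw$ solves \eqref{ps} with zero data at $t_k$ and source $\psi_kf+\psi_k'w$. Thus \eqref{short} bounds $w$ on $(t_{k+1},t_{k+2})$ in terms of $f$ and of $w$ on $(t_k,t_{k+1})$. Finitely many steps give (b) for $w_0=0$.

\emph{Step 4: initial data.} The field $w-w_0$ solves \eqref{ps} with zero data and the additional source $\nu\Delta w_0-v\cdot\na w_0-w_0\cdot\na v$. Since $a_j\le\rho^j/j!^\beta$, Lemma \ref{lem.rule} bounds its norm $\tn\cdot_\cF$ by $C\eps^{-1}\|w_0\|_{\rho,H^2}$. Here $n=0$ in that lemma, so no restriction on the time interval is needed. Theorem \ref{thm.lin} follows. \qed

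\section{Nonlinear stability: Proof of Theorem \ref{thm.nl}}

\begin{lemma}\label{lem.bil}
With the parameters of Theorem \ref{thm.lin}, we have $\tn{w\cdot\na w'}_\cF\le C\tn w_\cE\tn{w'}_\cE$, where $C$ is independent of $\nu$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.rule}, we may pass between vector fields and their components, and move $\na$ across $Z^I$, at the cost of a constant. It is thus enough to bound $\tn{gh}_\cF$ by $\tn g_{L^\infty H^1}\tn h_{L^2H^1}$ for scalar functions. We use the Leibniz rule, the inequality $\|gh\|_{L^2(D)}\ls\|g\|_{H^1}\|h\|_{H^1}$, and the identity $\gamma_l+\gamma_{j-l}=\gamma_j+Kj_0$. The claim then reduces to the boundedness in $j$ of
\[
\sum_{l=0}^j\binom jl\frac{a_j}{a_la_{j-l}}\le C(j_0)\sum_{l\le j/2}\binom jl^{1-\beta}(1+l)^{\beta j_0}.
\]
Here we used that $a_j$ is comparable to $\rho^jj!^{-\beta}(1+j)^{-\beta j_0}$. The last sum is bounded, because $\binom jl\ge2^l$ for $l\le j/2$.
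\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nl}]
For (a), choose $K$ in Theorem \ref{thm.lin}(a) so large that $\rho\le\rho_0$. For (b), fix $K$ and take $\rho=\rho_0\ge K^{-1/4}e^{KT}$. Let $\Phi(w)$ be the solution of \eqref{ps} with $f=r-w\cdot\na w$. By Theorem \ref{thm.lin} and Lemma \ref{lem.bil},
\begin{align*}
\tn{\Phi(w)}_\cE&\le C\nu^{-\alpha}\big(\mathcal D+\tn w_\cE^2\big),\\
\tn{\Phi(w)-\Phi(w')}_\cE&\le C\nu^{-\alpha}\big(\tn w_\cE+\tn{w'}_\cE\big)\tn{w-w'}_\cE .
\end{align*}
If $\mathcal D\le\nu^{2\alpha+1}$ and $\nu$ is small, $\Phi$ is a contraction of the ball of radius $2C\nu^{-\alpha}\mathcal D$. Its fixed point is a strong solution of \eqref{pns}, and strong solutions are unique.

For $t\le T_0$ we have $a_je^{-\gamma_jt}\ge c\,\rho_1^j/j!^\beta$, with $\rho_1=\frac12\rho e^{-KT_0}$ and $c>0$. This gives the Gevrey bound. The uniform bound follows from the anisotropic Sobolev inequality $\|w\|_{L^\infty(D)}\ls\sum_{|I|\le2}\|Z^Iw\|_{H^1(D)}$.
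\end{proof}

\appendix
\section{Proof of Lemma \ref{lem.rule}}

(1) The functions $Z_iy/y$ are $G^s$ on $\overline D$. The function $\chi$ belongs to $\cG$: in the collar it is the logistic function of $\log(y/\eps)$, and $Z_0$ is the derivative in that variable. Since $Z_im/m=\chi Z_iy/y$, we have $Z_i\mu/\mu\in\cG$. Also, each $[Z_i,Z_k]$ is a $G^s$ combination of $Z_0,\dots,Z_6$.

In both cases of the statement, commutation with $Z_i$ therefore acts on the array of coefficients (divided by $\mu$ in the first case) as $Z_i+c_i$, with a matrix $c_i$ in $\cG$ or in $G^s(\overline D)$. Apply $l$ such operators to an array $c$, and expand. Suppose that the derivatives of order $i$ of $c$ and of the matrices are bounded by $A^{i+1}i!^s$. In each term the product of the factors $i!^{s-1}$ is at most $l!^{s-1}$. The remaining sum is majorized by
\[
\Big(\frac d{dz}+\phi\Big)^l\phi\,\Big|_{z=0}=(l+1)!\,A^{l+1},\qquad\phi(z)=\frac A{1-Az},
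\]
where we used $\phi'=\phi^2$. This gives the stated bounds. In the $G^s$ case, one more derivative is handled in the same way.

(2) For $i\le j+n$ and $t\le1/K$ we have $e^{-\gamma_jt}\le e^ne^{-\gamma_it}$. If $n=0$, this holds for all $t\ge0$. Moreover $\Lambda_iE_{i-1}\le E_i\le2\Lambda_iE_{i-1}$, and $(\Lambda_i)$ is slow with $\Lambda_i\ge2$. There are $\binom jl$ subwords of length $l$. Their total contribution is thus bounded by a constant times
\[
\lambda_j\Lambda_j^nE_j\,(1+l)^CC_0^l\,l!^{s-1}\prod_{i=0}^{l-1}\frac{j-i}{\Lambda_{j-i}} .
\]
Each factor of the product is at most $\rho(j+j_0-i)^{1-\beta}$. The first $k$ factors give $\ls(\kappa\sigma_j)^k$. For the others we use $j\ge l$ and \eqref{radius}: their product is at most $(4C_0)^{k-l}(l-k)!^{1-s}$. What remains is the convergent series $\sum_l(1+l)^{C+k}4^{-l}$. \qed

\begin{thebibliography}{99}
\small
\bibitem{BNNT} C. Bardos, Trinh T. Nguyen, Toan T. Nguyen, E. S. Titi. The inviscid limit for the 2D Navier--Stokes equations in bounded domains. \emph{Kinet. Relat. Models} 15 (2022).
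\bibitem{CWZ} Q. Chen, D. Wu, Z. Zhang. On the $L^\infty$ stability of Prandtl expansions in Gevrey class. arXiv:2004.09755.
\bibitem{FTZ} M. Fei, T. Tao, Z. Zhang. On the zero-viscosity limit of the Navier--Stokes equations in $\R^3_+$ without analyticity. \emph{J. Math. Pures Appl.} 112 (2018).
\bibitem{GMM1} D. G\'erard-Varet, Y. Maekawa, N. Masmoudi. Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows. \emph{Duke Math. J.} 167 (2018).
\bibitem{GMM2} D. G\'erard-Varet, Y. Maekawa, N. Masmoudi. Optimal Prandtl expansion around a concave boundary layer. \emph{Anal. PDE} 17 (2024); arXiv:2005.05022.
\bibitem{Gr1} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{Gr2} E. Grenier. On the stability of boundary layers of incompressible Euler equations. \emph{J. Differential Equations} 164 (2000).
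\bibitem{GGN} E. Grenier, Y. Guo, T. T. Nguyen. Spectral instability of characteristic boundary layer flows. \emph{Duke Math. J.} 165 (2016).
\bibitem{GN} E. Grenier, T. T. Nguyen. $L^\infty$ instability of Prandtl layers. \emph{Ann. PDE} 5 (2019).
\bibitem{GLMZ} Y. Guo, H. Li, X. Ma, M. Zhang. Validity of three-dimensional axisymmetric steady Prandtl expansion. arXiv:2611.02492.
\bibitem{KVW} I. Kukavica, V. Vicol, F. Wang. The inviscid limit for the Navier--Stokes equations with data analytic only near the boundary. \emph{Arch. Ration. Mech. Anal.} 237 (2020).
\bibitem{LMY} W.-X. Li, N. Masmoudi, T. Yang. Well-posedness in Gevrey function space for 3D Prandtl equations without structural assumption. \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{LWY1} C.-J. Liu, Y.-G. Wang, T. Yang. On the ill-posedness of the Prandtl equations in three-dimensional space. \emph{Arch. Ration. Mech. Anal.} 220 (2016).
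\bibitem{LWY2} C.-J. Liu, Y.-G. Wang, T. Yang. A well-posedness theory for the Prandtl equations in three space variables. \emph{Adv. Math.} 308 (2017).
\bibitem{Mae} Y. Maekawa. On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane. \emph{Comm. Pure Appl. Math.} 67 (2014).
\bibitem{MR} N. Masmoudi, F. Rousset. Uniform regularity for the Navier--Stokes equation with Navier boundary condition. \emph{Arch. Ration. Mech. Anal.} 203 (2012).
\bibitem{SC} M. Sammartino, R. E. Caflisch. Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II. \emph{Comm. Math. Phys.} 192 (1998).
\bibitem{SH} P. J. Schmid, D. S. Henningson. \emph{Stability and Transition in Shear Flows}. Springer, 2001.
\bibitem{Sohr} H. Sohr. \emph{The Navier--Stokes Equations: An Elementary Functional Analytic Approach}. Birkh\"auser, 2001.
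\bibitem{Sq} H. B. Squire. On the stability for three-dimensional disturbances of viscous fluid flow between parallel walls. \emph{Proc. Roy. Soc. London A} 142 (1933).
\end{thebibliography}
\end{document}
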